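# Interactive Realizers and the Cost of Learning in the Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study interactive realizers under polynomial bounds, relative to an oracle. We prove that $\mathbf{EM}_2$-realizers can handle a finite principle applied to data learned in the limit if and only if $\mathbf{EM}_1$-realizers can handle it for data given outright. As a consequence, the theory $APC_2(\alpha)$ of approximate counting proves a $\forall\Sigma^b_1(\alpha)$ sentence that $T^2_2(\alpha)$ does not prove.

## 1. Introduction

Herbrand's theorem and Hilbert's substitution method taught logicians that a classical existence proof contains a procedure of trial and correction. Coquand [1995] read this procedure as a strategy with backtracking. Berardi and de'Liguoro [2010] gave it a compositional form for $\mathbf{EM}_1$, excluded middle over $\Sigma^0_1$ formulas. In their model Skolem functions take provisional values, terms denote limits of guesses in the sense of Gold [1965], and a realizer inspects the current guesses and either accepts them or points to a mistake.

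Two concerns run through that work: the extension to the schemata $\mathbf{EM}_k$, and the efficiency of the extracted algorithms as opposed to blind search. The extension has since been carried out. It does not tell us what a further level of excluded middle is worth, because without a bound on resources every witness can be found by search anyway.

We therefore keep the Skolem axioms of Berardi and de'Liguoro, allow $k$ levels of them, and replace primitive recursion by polynomial time with an oracle. A realizer is then a shallow decision tree. It reads the input and the current guesses, and returns either a solution or a violated Skolem axiom. Levels one and two correspond to the bounded arithmetics $T^1_2$ and $T^2_2$, and to the search classes PLS and CPLS.

Take now a finite principle, for instance that $2N$ objects cannot be encoded by $N$ codes. A proof may apply it to an encoding that is given outright, or to one that is itself learned in the limit by means of $\mathbf{EM}_1$. In the second case one more level clearly suffices. The question is whether it is needed, even when the conclusion of the proof can be checked by direct computation.

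The main result is that it is always needed at the second level. For every finite principle $G$ we construct a search problem that follows from $G$ applied to learned data. From any realizer of level two for this problem we recover a realizer of level one for $G$. We call this the *inversion theorem*.

For the encoding principle this decides a comparison in bounded arithmetic. The principle for learned data underlies Jeřábek's theory $APC_2$. Kołodziejczyk and Thapen [2022] proved that $T^2_2$ has a relativized NP search problem that is not provably total in $APC_2$. We prove the converse non-inclusion, so the two theories are incomparable already on such problems. The contrast with given data is sharp, since for them $T^2_2$ does prove the principle [Maciel et al. 2002].

The usual route to such a bound is to fix a random restriction that simplifies all existential questions at once. Limits resist this approach. Knowing the *sum* of the times at which several sequences of guesses stop, one can certify all their limits by a single existential question, and those limits may encode further sums. We use instead an adversary who chooses, during the interaction, when each sequence stops. He protects a universal claim by stopping a few sequences early. He can do so only rarely, and we prove it by showing that each such stop requires a new coincidence in the random data.

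## 2. Polynomial time arithmetic plus $\mathbf{EM}_k$ axioms

We follow the conventions of Kołodziejczyk and Thapen [2022]. The language has a symbol for each polynomial time function with oracle $\alpha$. A $\Sigma^b_k(\alpha)$ formula has at most $k$ alternating blocks of bounded quantifiers, the first existential, before a quantifier free matrix. The theory $T^k_2(\alpha)$ is $PV(\alpha)$ with induction for these formulas. The theory $APC_2(\alpha)$ adds to $T^1_2(\alpha)$ the statement that no $P^{NP(\alpha)}$ function maps $[N]$ onto $[2N]$. It is contained in $T^3_2(\alpha)$.

A *problem* consists of finitely many variables with finite domains and a set of *forbidden patterns*. These are partial assignments, one of which is contained in every total assignment. The task is to find such a pattern. An unsatisfiable CNF is a problem. A *term* is a conjunction of equations between variables and values, and a *DNF of width $c$* is a list of terms with at most $c$ equations each.

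**Definition 2.1 (Realizers).** A *tower of height $k$* over a problem is a set of symbols of levels $1,\dots,k$. Each symbol $\varphi$ has predicates $P_{\varphi,i}$, which are decision trees querying variables and symbols of lower level. It takes as values the indices $i$ and a value $*$. Its axioms are

$$(\chi)\quad P_{\varphi,i}\to\varphi\ne *\qquad\qquad(\varphi)\quad \varphi=i\to P_{\varphi,i}.$$

A *realizer of level $k$* is such a tower with a decision tree querying variables and symbols. On every branch the answers must either contain a forbidden pattern or falsify an axiom. The realizer has *cost* $c$ if all trees have depth at most $c$, and there are at most $2^c$ symbols, each with at most $2^c$ predicates.

Here $\varphi\neq *$ plays the role of the predicate $\chi$ of Berardi and de'Liguoro. We call a forbidden pattern or a falsified axiom a *fault*.

**Definition 2.2 (Learnability).** A problem $H$ is *learnable from* $G$ if there are:

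1. a tower of height one over $H$;
2. decision trees computing a value for each variable of $G$ from the variables of $H$ and the symbols;
3. for each forbidden pattern of $G$, a decision tree that finds a fault whenever the computed values contain that pattern.

Cost is measured as before.

**Proposition 2.3.** *If $H$ is learnable from $G$ and $G$ has a realizer of level one, both at cost $c$, then $H$ has a realizer of level two and cost $O(c^2)$.*

*Proof.* Substitute the trees of (2) into the realizer, whose symbols move to level two. When it finds a pattern of $G$, apply (3). ∎

**Proposition 2.4 (Extraction).** *Suppose $T^2_2(\alpha)\vdash\forall x\exists y\,R(x,y)$ with $R$ quantifier free. For each $x$ there are a tower of height two over the bits of $\alpha$ and a decision tree, of cost $|x|^{O(1)}$, such that each branch verifies $R(x,y)$ for some $y$ or falsifies an axiom.*

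*Proof.* For each of the finitely many induction formulas $\exists u\le t\,\forall v\le t'\,A$ in the proof, introduce two Skolem functions. The first, $\varphi$, is for $\exists v\le t'\,\neg A$. The second, $\psi$, is for $\exists u\le t\,(\varphi=*)$. By their axioms the induction formula is equivalent to $\psi\ne *$.

Consider the universal sentences about polynomial time functions with oracles $\alpha,\varphi,\psi$ that hold for all interpretations respecting the bounds. By binary search they prove quantifier free induction. Herbrand's theorem now gives finitely many terms which, in every interpretation, supply either a witness $y$ or a false instance of an axiom. Evaluate and check them in turn. ∎

A CNF $F$ is *$W$-consistent* if there is a nonempty family $\mathcal A$ of partial assignments of size at most $W$ with three properties. It is closed under subsets, no member falsifies a clause, and each member of size less than $W$ extends within $\mathcal A$ to any given variable.

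**Lemma 2.5.** *A CNF in at most $m$ variables that is not $W$-consistent has a realizer of level one and cost $O(W\log m)$.*

*Proof.* Define the *lost* assignments of size at most $W$ inductively. An assignment is lost if it falsifies a clause, or has a lost proper subset, or has size less than $W$ and both its extensions to some new variable are lost. The remaining assignments have the three properties above, so the empty assignment must be lost.

List the lost assignments $\rho_1,\dots,\rho_r=\emptyset$ in order of generation. Let $\psi_j$ have the predicates "$\rho_i$ holds" for $i\le j$. If $\psi_r=*$ we have a fault. Otherwise binary search finds $j$ with $\psi_j\ne*$ and $\psi_{j-1}=*$. Barring a fault, $\rho_j$ holds. Then it falsifies a clause, or at most one more query shows that an earlier $\rho_i$ holds, contrary to $(\chi)$. ∎

## 3. Layers of guesses and their limits

Until Section 6, fix an unsatisfiable CNF $F$ whose clauses have between one and three variables, each variable occurring in at most three clauses.

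Form a graph whose vertices are the clauses, the variables and an *anchor* $o$. Join each clause to its variables and to $o$. Every vertex other than $o$ has degree at most four. Let $m$ be the number of vertices, assumed large, and put

$$n=m^{10},\qquad L=m^{24},\qquad K=2m+1,\qquad J=(m+1)^2 .$$

A *slot* is an element $s$ of $\{0,1\}^3$. At a clause it assigns $s_i$ to the $i$-th variable. At a variable it stands for the value $s_1$.

Each edge colours the slots at its two ends. On an edge from a clause to a variable, the colour is the value given to that variable. On the edge from $o$ to a clause $C$, a slot of $C$ has colour 1 when it satisfies $C$. The slots of $o$ are coloured with the same class sizes, a fixed slot $s^0$ having colour 1. Along each edge we tacitly rename the slots at one end so that the two colourings coincide.

Each vertex has a *layer*. Each edge is a chain of further, *interior* layers joining those of its endpoints, divided into $2J$ *segments* of $n+1$ consecutive layers. Two consecutive layers form a *link*. A *position* in a layer is a pair $(\ell,x)$, with *row* $\ell\in[2L]$ and *cell* $x\in\{0,1\}^3\times[n]$. A cell has the colour of its slot.

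**Definition 3.1 (The problem $\widehat F$).** Each layer $\lambda$ has a variable $r_\lambda$ ranging over cells, and a bit for each position, saying whether it is *marked*. Each link $(\lambda,\lambda')$ has an *offset* $d\in[-2L,2L]$ and cell-valued *pointers* $\pi(\ell,x)$, $\pi'(\ell,x)$. The forbidden patterns are the violations of the following requirements.

1. The position $(1,r_\lambda)$ is marked in $\lambda$.
2. Suppose $(\ell,x)$ is marked in $\lambda$ and $\ell+d\ge1$, and put $x'=\pi(\ell,x)$. Then $(\ell+d,x')$ is a marked position of $\lambda'$, the cell $x'$ has the colour of $x$, and $\pi'(\ell+d,x')=x$. The same holds from $\lambda'$ to $\lambda$, with $-d$ for $d$ and the pointers exchanged.
3. In the anchor only $(1,r_o)$ is marked, and $r_o$ has slot $s^0$.

The problem has size $m^{O(1)}$, and each pattern involves at most five variables. The *scope* of a variable is the vertex $v$ if it belongs to the layer of $v$, and otherwise the edge to which it belongs. Bits and pointers are *located at* the position that indexes them. The *vertices of a term* are those in the scopes of its variables.

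Rows should be read as time and marks as guesses, so that the highest mark of a layer is its limit. The next proposition shows in particular that $\widehat F$ is a problem.

**Proposition 3.2.** *$\widehat F$ is learnable from $F$ at cost $O(\log^2m)$.*

*Proof.* For each layer take symbols for "some position in row $\ell$ or above is marked" and for "some position in row $\ell$ other than $(\ell,x)$ is marked".

Start from $(1,r_\lambda)$ and perform binary search, checking every witness. We find either a fault or a marked position $(a,x)$ for which the symbol of row $a+1$ is $*$ (or $a=2L$). Call it the *top* of $\lambda$. One more symbol either declares it *sole* or supplies a second mark in row $a$.

Let $(\lambda,\lambda')$ be a link with tops in rows $a$ and $b$, the first being sole. If $a+d>b$ or $a+d<b$, following the pointer from the appropriate top yields a fault. If $a+d=b$, every mark in row $b$ points back to the top of $\lambda$, barring a fault. By (2) there is then only one such mark, and it has the same colour. Thus each link preserves the property "the top is sole and has a given colour", or yields a fault.

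Give each variable of $F$ the value of the slot of its top, or 0 if the search fails. Suppose a clause $C$ is false under these values. Barring a fault, the anchor has a sole top of colour 1. Binary search along its edge to $C$ finds a fault, unless the top of $C$ is sole and satisfies $C$. In that case it disagrees with the value of one of the variables of $C$, and binary search along that edge finds a fault. ∎

## 4. Random states of knowledge

We now describe local solutions of $\widehat F$ that change very little when time advances.

**Definition 4.1 (Data).** The *data* consist of the following independent uniform choices:

1. a *base* $h_\lambda\in\{2,\dots,L+1\}$ for each layer, except that $h_o=1$;
2. an *address* in $[n]$ for each *token* $(\lambda,k,s)$, where $\lambda$ is a layer, $k\in[-L,K]$ is an *age*, and $s$ is a slot;
3. a colour preserving permutation $\theta_{\lambda,k}$ of the slots for each interior layer and each age;
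4. for each segment, one of the $n$ links inside it, called its *seam*.

For the layer of a vertex, $\theta_{\lambda,k}$ is the identity. The token $(\lambda,k,s)$ lies in row $h_\lambda+k$, in the cell formed by $\theta_{\lambda,k}(s)$ and its address. It is ignored if that row is below 1.

A *state* of a vertex $v\ne o$ is a pair $(t,s)$ of a *stage* $t\in[m]$ and a slot. Its age is $2t$ if $v$ is a variable and $2t+1$ if $v$ is a clause. The anchor has the single state $(0,s^0)$, of age 0. Adjacent vertices thus have different ages.

States of the endpoints of an edge are *legal* if their slots have the same colour. We write $\sigma\le\sigma'$ if each vertex has either the same state in both, or a strictly later stage in $\sigma'$.

**Definition 4.2 (The assignment of a state).** A layer that *follows* a vertex of age $k$ and slot $s$ *shows* all its tokens of age less than $k$, and the token of age $k$ and slot $s$. Its other tokens are *hidden*. The marked positions are those of the shown tokens, and $r_\lambda$ is the least marked cell in row 1. The layer of a vertex follows that vertex.

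On each edge, rank the pairs of stages of the endpoints lexicographically from 1 to $J$. In a legal state whose pair has rank $r$, the *active* segment is the $r$-th, counted from the endpoint of greater age. Its seam is the *active seam*. The layers on each side of this seam follow the endpoint on that side.

The offset of a link is the difference of the highest marked rows of its layers. Pointers connect shown tokens with the same index $s$ in corresponding rows. At the active seam, however, they exchange the slots of the two endpoints. All remaining pointers have a fixed default value.

This assignment violates no requirement on the scopes where it is defined. Different pairs of stages have different active segments.

**Lemma 4.3 (Stability).** *Let $\sigma\le\sigma'$ be legal states of a scope. Every token shown at $\sigma$ is shown at $\sigma'$. A variable whose value changes either belongs to the active seam of $\sigma$ or of $\sigma'$, or is located at a token hidden at $\sigma$ and shown at $\sigma'$.*

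*Proof.* For the first claim only a layer that changes sides needs attention. Say it follows $u$ at $\sigma$ and $v$ at $\sigma'$. If $u$ had the greater age in both states, its side could only have grown. So $v$ has the greater age in at least one of them, and the age of $v$ at $\sigma'$ exceeds that of $u$ at $\sigma$. The claim follows.

At a link that is active in neither state, the offset is the difference of the bases, and a shown token keeps its pointers. Row 1 never changes. This gives the second claim. ∎

From now on $c$ is an integer with $\log^2m\le c$ and $c^{18}<m$. Put $\delta=m^{-9}$.

**Lemma 4.4 (Invisibility of seams).** *Fix a legal state of some scopes, and let $Y$ be its assignment to their variables. Let $\Lambda$ be either its active segment on one edge, or the layer of a vertex $u\neq o$ together with the interiors of some edges at $u$. Fix all data outside $\Lambda$.*

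*The joint law of $Y$ and the seams in $\Lambda$ is within total variation $m^{-10}$ of a product law in which the seams are uniform. In the second case, if the scopes are $u$ and those edges, this product law does not depend on the stage of $u$.*

*Proof.* Given the seams, the highest marked rows of the layers in $\Lambda$ are independent. Each is uniform on a translate of $\{2,\dots,L+1\}$ by at most $K$. Removing the translations costs at most $|\Lambda|K/L\le 9m^{12}\cdot3m/m^{24}\le m^{-10}$ in total variation.

Given these rows, the permutations and addresses in the shown rows are independent and uniform, whatever the ages. Moving the active seam only renames the tokens of the intervening layers by a colour preserving transposition. This preserves the law of their permutations and addresses. So the law of $Y$ no longer depends on the seams or, in the second case, on the stage of $u$. ∎

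**Lemma 4.5 (One rising vertex).** *Let $I$ be a set of edges at $u\ne o$. Let $\sigma\le\sigma'$ be legal states of $u$ and these edges that differ only in the stage of $u$. Fix all data except those of the layer of $u$ and the interiors of the edges in $I$. If $D$ is a DNF of width $c$ in the variables of these scopes, then*

$$\Pr[D\text{ is false at }\sigma\text{ and true at }\sigma']\le\delta .$$

*Proof.* By Lemma 4.4, the probabilities that $D$ is true at $\sigma$ and at $\sigma'$ differ by at most $2m^{-10}$. It suffices to bound the opposite event, that $D$ is true at $\sigma$ and false at $\sigma'$.

In that event, by Lemma 4.3, the first term true at $\sigma$ has a variable in a seam or at a hidden token of the varying layers. This term is a function of the assignment at $\sigma$. The first possibility has probability at most $c/n+m^{-10}$, by Lemma 4.4. The second has probability at most $c/n$, since that assignment does not depend on the addresses of hidden tokens. Finally $3m^{-10}+2c/n\le\delta$. ∎

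## 5. Conditions, guides and forcing

Assume that $F$ is $c^{18}$-consistent, with family $\mathcal A$. Fix a family $\mathcal D$ of at most $2^{2c^2}$ DNFs of width $c$ in the variables of $\widehat F$.

**Definition 5.1 (Conditions).** A *condition* $p$ gives states to a set of vertices containing $o$, which are called *frozen*. The other vertices are *free*. We require that the slots agree on the values of the variables of $F$, that these values form a member of $\mathcal A$, and that the slot of each frozen clause satisfies it.

A term is *true under $p$* if its vertices are frozen and it holds in the resulting assignment. It is *alive at $(p,t)$* if it is true under an extension of $p$ whose new vertices have stage $t$.

Edges between frozen vertices are legal. Conditions are closed under restrictions that keep $o$. Those with fewer than $c^{17}$ vertices extend to any further vertex at any stage. Whether something is a condition does not depend on the data.

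Put

$$a=c^5,\qquad b=c^7,\qquad \kappa=3c^8,\qquad B=3c^{11}.$$

There will be at most $c$ rounds. Round $i$ owns the stages in $((i-1)aB,\ iaB]$, all of which are less than $m$.

**Definition 5.2 (Guides).** A *claim* is a pair $(T,D)$ of a term with at most $c^2$ equations and a member of $\mathcal D$. A *guide* for it, over $p$ in round $i$, is a condition $g\supseteq p$ such that:

1. $g$ has at most $\kappa$ vertices, and its new vertices have stages later than those of round $i$;
2. $T$ is true under $g$;
3. no term of $D$ is alive at $(g,m)$.

A guide shows that the claim could hold later. We cannot simply adopt it, because it may use up the whole allowance $\kappa$. The next construction makes the claim hold now, at a much smaller price.

**Definition 5.3 (Forcing a claim).** Given $p$, a claim $(T,D)$ and a guide $g$, a round enlarges $p$ in four steps.

*Start.* Freeze the free vertices of $T$ in their states in $g$.

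*Scan.* Go through the stages $t$ of the round in increasing order. If no term of $D$ is alive at $(p,t)$, end the scan at this $t$. Otherwise let $U$ be the first alive term, true under an extension $q$ at stage $t$.

- If a variable of $U$ belongs to the active seam, under $q$, of an edge with a free endpoint, call $t$ a *miss* and continue.
- Otherwise extend $g$ at stage $m$ to the vertices of $U$. This preserves (3), so $U$ is false under $g$. Choose a variable of $U$ with different values under $q$ and $g$, and let $S$ be its scope. Freeze the free vertices of $S$ in their states in $g$. Call this an *import* and continue.

*Sweep.* Fix an order of the vertices and start with $A=\emptyset$. Call an extension of $p$ *$u$-late* if its new vertices have stages at least $t$, and exactly $t$ when they belong to $A$ or come after $u$. Repeat the following while some term of $D$ is true under a $u$-late extension for some $u$. Take the least such $u$, the *pivot*, and the first such term $U$. Add the free vertices of $U$ to $A$.

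*Finish.* Extend $p$ to $A$ at stage $t$, taking the first available choice of slots.

In a sweep step, the pivot is a free vertex of $U$ outside $A$, and it has stage greater than $t$ in the extension. This follows from its minimality and from the way the scan ended. Note also that deleting terms other than $U$ from $D$ changes neither the pivot nor $U$.

**Lemma 5.4 (Persistence).** *After the round, $T$ is true under $p$, and no term of $D$ is true under an extension of $p$ whose new vertices have stages at least $t$.*

*Proof.* The first assertion is ensured at the start. A counterexample to the second would be $u$-late for the last vertex $u$, so the sweep would not have ended. ∎

A *run* begins with only the anchor frozen and performs at most $c$ rounds, with arbitrary claims and guides. Rounds may be skipped. We halt a run if it reaches $a$ imports, or $b$ sweep steps, or $B$ consecutive misses.

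Until then each scan stays within the stages of its round. Moreover $p$ has at most $1+2c^3+2a+2cb\le\kappa-2c$ vertices, and the extended guides have at most $\kappa+2ca$. So all the extensions we need exist.

**Lemma 5.5 (Few coincidences).** *For some choice of the data, no run is ever halted.*

*Proof.* We show that each cause of halting has probability less than $1/3$, using the following observation three times. Let $\xi_1,\dots,\xi_r$ be disjoint blocks of the data. Suppose that the event $\mathcal E_j$ does not depend on $\xi_{j+1},\dots,\xi_r$, and has probability at most $\delta$ given everything except $\xi_j$. Integrating from the last block to the first gives

$$\Pr[\mathcal E_1\cap\dots\cap\mathcal E_r]\le\delta^r. \tag{1}$$

In each application a *record* describes the $j$-th event, and there are at most $m^7$ possible records.

*Misses.* There are at most $2^{c^9}$ choices of a condition $p$ with at most $\kappa$ vertices, a DNF $D$ and a first stage. Fix them, and suppose that $B$ consecutive stages are misses.

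Each miss comes with a term and an active segment. These segments are distinct, because the edge has a free endpoint. A variable *touches* a segment if it belongs to one of its layers or to a link with a layer in it. A term touches at most $2c$ segments. We can therefore select $r=c^{10}$ misses, in increasing order, so that no selected term touches a later selected segment.

Record the stage, the edge and its slots for each selected miss. Let $\xi_j$ be the data of the $j$-th segment, including its seam. Delete the terms touching later recorded segments. Among the others, consider the first term that is alive at the recorded stage with the recorded slots on the edge. Let $\mathcal E_j$ say that it has a variable in the seam of the $j$-th segment.

For the actual records this term is the original one, so all $\mathcal E_j$ hold. The event $\mathcal E_j$ does not depend on later blocks. The term depends on $\xi_j$ only through the assignment to the edge, so Lemma 4.4 bounds the conditional probability by $c/n+m^{-10}\le\delta$. By (1), the total probability is at most $2^{c^9}(m^7\delta)^{c^{10}}<1/3$.

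*Imports.* The *outline* of a run lists, for each round performed, the DNF, the states frozen at the start, and the stage where the scan ends. There are at most $2^{c^4}$ outlines.

For the $j$-th import record its stage $t_j$, its scope $S_j$, the free vertices of $S_j$, the state $\sigma_j$ of $S_j$ under $q$, and the imported states. First fix the active seams of the states $\sigma_j$. Let $\xi_j$ consist of:

- the addresses of the tokens hidden at $\sigma_j$ in layers that are interior to $S_j$ or belong to its free vertices;
- if $S_j$ is an edge, the seams for the pairs of stages that lie strictly above that of $\sigma_j$ in the product order.

These blocks are disjoint, since an import freezes its whole scope. As $t_j$ is not a miss, Lemma 4.3 shows that the chosen variable is located at one of these tokens or belongs to one of these seams.

We replay the run from the outline and the records. In each sweep, we delete the terms containing a recorded free vertex of a later import. No term chosen in the actual sweep is deleted, since all its vertices are frozen in that round. Every variable depending on $\xi_j$ has a recorded free vertex of $S_j$ in its scope. Hence the replay yields the condition $p_j$ preceding the $j$-th import without using $\xi_j,\xi_{j+1},\dots$.

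In an actual run, for every $i>j$, each vertex of $S_i$ either is frozen by $p_j$ in its state in $\sigma_i$, or is free and has stage greater than $t_j$ in $\sigma_i$. The recorded free vertices of $S_i$ are free in $p_j$. Let $\mathcal E_j$ assert these facts about $p_j$, the agreement of $p_j$ with the $j$-th record, and the following:

> The first term alive at $(p_j,t_j)$ with $S_j$ in state $\sigma_j$ has a variable at one of the tokens, or in one of the seams, of $\xi_j$.

This term is the one chosen in the actual run. It does not depend on $\xi_j$, whose tokens are hidden and whose seams are inactive at $\sigma_j$. By Lemma 4.3 it does not depend on later blocks either. Each of its variables meets a given kind of location in $\xi_j$ with probability at most $1/n$. So $\mathcal E_j$ has conditional probability at most $2c/n\le\delta$. The total probability of reaching $a$ imports is at most $2^{c^4}(m^7\delta)^a<1/3$.

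*Sweep steps.* Fix the outline and the records of the fewer than $a$ imports. There are at most $2^{c^6}$ choices.

For the $j$-th sweep step record its round, its pivot $u_j$, and the set $I_j$ of edges at $u_j$ that are scopes of variables of the chosen term. Record also the states $\sigma'_j$ of $u_j$ and the endpoints of $I_j$ in an extension making that term true. Let $\xi_j$ be the data of the layer of $u_j$ and the interiors of the edges in $I_j$.

A pivot is not a vertex of any term chosen in an earlier sweep step. So the blocks are disjoint, and we can replay each step after deleting the terms that contain a later piv. This determines $p$ and $A$ before step $j$ without using $\xi_j,\xi_{j+1},\dots$.

Now consider the terms of $D$ that contain no later pivot and whose scopes containing $u_j$ are among $u_j$ and $I_j$. Split each into its *inner* equations, which have those scopes, and its *outer* equations. Let $D_j$ list the inner parts of the terms whose outer parts are true under some $u_j$-late extension containing $\sigma_j'$. This DNF does not depend on $\xi_j$ or on later blocks.

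Let $\sigma_j$ be $\sigma_j'$ with the stage of $u_j$ lowered to the stage at which the scan ended. In the actual run $D_j$ is true at $\sigma_j'$. It is false at $\sigma_j$, since otherwise there would be a smaller pivot or the scan would not have ended. Let $\mathcal E_j$ be the conjunction of these two facts. Lemma 4.5 bounds its conditional probability by $\delta$. The total probability is at most $2^{c^6}(m^7\delta)^b<1/3$. ∎

**Remark 5.6.** A single sweep step may freeze $2c$ vertices, but its record has only $O(\log m)$ bits. The other vertices and their slots are recovered by replay. This is why the slots are chosen canonically at the finish and are not copied from the guide.

## 6. The inversion theorem

**Proposition 6.1.** *If $F$ is $c^{18}$-consistent and $c\ge\log^2m$, then $\widehat F$ has no realizer of level two and cost $c$.*

*Proof.* Since $F$ is unsatisfiable, $c^{18}<m$. Suppose such a realizer exists. We may assume that no branch repeats a query. For a symbol $\varphi$ of level one, let $D_\varphi$ list the accepting branches of its predicates. Let $\mathcal D$ consist of the unions of at most $c$ such lists, and fix data as in Lemma 5.5.

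A *proposal* assigns values to at most $c$ variables and symbols of level one. It also supplies an accepting branch of $P_{\varphi,i}$ for each assignment $\varphi=i$ with $i\neq *$. It determines a claim $(T,D)$: the term $T$ collects its equations on variables and these branches, and $D$ is the union of the $D_\varphi$ with $\varphi=*$.

We answer each query in one round, keeping a condition $p$ and a table of values for symbols of level one. To *adopt* a proposal that agrees with the table and has a guide, we force its claim and enter its values in the table.

- *A variable.* Extend $p$ to its scope at stage $m$. This is a guide for some value, which we adopt and return.
- *A symbol $\varphi$ of level one.* If it is in the table, return that value. Otherwise, if a term of $D_\varphi$ is alive at $(p,m)$, we have a guide for some $\varphi=i$. If none is, $p$ itself is a guide for $\varphi=*$. Adopt and return the value.
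- *A symbol $\psi$ of level two.* Look for an accepting branch of some $P_{\psi,i}$ that can be completed to a proposal agreeing with the table and having a guide. If there is one, adopt it and return $i$. Otherwise return $*$.

No run is halted, so we reach a leaf with a condition $p^*$ of at most $\kappa$ vertices. All answers about variables agree with $p^*$. By Lemma 5.4, for each adopted claim $(T,D)$, the term $T$ is true under $p^*$ and no term of $D$ is alive at $(p^*,m)$.

The answers contain no forbidden pattern, since edges between frozen vertices are legal. No axiom $(\varphi)$ is falsified, because each value other than $*$ is supported by an adopted accepting branch. No axiom $(\chi)$ of level one is falsified, because $\varphi=*$ excludes a term of $D_\varphi$ being true under $p^*$.

Finally, suppose that we answered $\psi=*$ at level two, and that the answers contain an accepting branch of some $P_{\psi,i}$. Complete it to a proposal using the branches adopted for its symbols. It agrees with the table of the round in which $\psi$ was queried. All vertices frozen since that round have later stages. Hence $p^*$ was a guide for the proposal in that round, and we would not have answered $*$.

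The leaf therefore has no fault, a contradiction. ∎

**Theorem 6.2 (Inversion Theorem).** *Let $G$ be an unsatisfiable CNF of size $M\ge2$ and width $k\geq1$. There is a problem $G'$ of size $M^{O(1)}$ such that:*

1. *$G'$ is learnable from $G$ at cost $(k\log M)^{O(1)}$;*
2. *if $G'$ has a realizer of level two and cost $c$, then $G$ has a realizer of level one and cost $(ck\log M)^{O(1)}$.*

*Proof.* We may assume that $G$ is large and has no empty clause. Split its wide clauses into clauses of width three by auxiliary variables. Then replace the occurrences of each variable by separate copies, joined by a cycle of implications. Call the result $F$, and put $G'=\widehat F$.

Given an assignment to $F$, read the variables of $G$ from their first copies. A false clause of $G$ leads to a false clause of $F$: inspect its pieces, and use binary search on a cycle if two copies disagree. With Proposition 3.2 this gives (1).

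For (2), increase $c$ to at least $\log^2m$. By Proposition 6.1, $F$ is not $c^{18}$-consistent. By Lemma 2.5 it has a realizer of level one and cost $O(c^{18}\log m)$. Substitute for each variable of $F$ its intended value, which depends on at most $k$ variables of $G$. A clause of $F$ can then be false only if the clause of $G$ from which it arose is false. This gives the required realizer for $G$. ∎

Together with Proposition 2.3 we obtain the statement announced in the introduction. Call a cost *small* if it is polylogarithmic in the size of the given CNF.

**Corollary 6.3.** *Let $G$ range over a family of unsatisfiable CNFs of polylogarithmic width. The following are equivalent.*

1. *The family has realizers of level one and small cost.*
2. *Every family learnable from it at small cost has realizers of level two and small cost.*

For $N$ a power of two, let $G_N$ be the CNF asserting that $\mathrm{dec}(\mathrm{enc}(v))=v$ for all $v\in[2N]$. Here $\mathrm{enc}:[2N]\to[N]$ and $\mathrm{dec}:[N]\to[2N]$ are written in binary. It has polynomial size and width $O(\log N)$.

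**Corollary 6.4.** *For some $\varepsilon>0$ and all large $N$, the problem $G_N'$ has no realizer of level two and cost $N^\varepsilon$.*

*Proof.* By Theorem 6.2 it suffices to recall why $G_N$ has no realizer of level one and cost $c$ when $c^2<N$.

Maintain a partial matching between $[2N]$ and $[N]$, defining both functions on matched elements. Answer a query to a variable by matching the relevant element. For a symbol, add at most $c$ pairs that make one of its predicates accept, if possible, and return that index. Otherwise return $*$.

At most $c^2$ pairs are used, and no clause or axiom $(\varphi)$ is falsified. If an axiom $(\chi)$ were falsified, the pairs read by its predicate would have been available when we answered $*$. ∎

**Theorem 6.5 (Approximate counting and $\mathbf{EM}_2$).** *Some $\forall\Sigma^b_1(\alpha)$ sentence is provable in $APC_2(\alpha)$ but not in $T^2_2(\alpha)$.*

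*Proof.* For $x$ of length $\ell$, read $\alpha$ as describing the following objects, with names and values of length at most $\ell$:

- a positive number $N$ and an assignment to some variables;
- a tower of height one over these variables;
- decision trees computing $\mathrm{enc}$ and $\mathrm{dec}$ from variables and symbols;
- a further decision tree $Q_v$ for each $v\in[2N]$.

Trees are given by their next-move functions and are cut off after $\ell$ steps, with default outputs. Thus every oracle describes such a system.

Let $\Phi$ say that for every $x$ there are $v$ and a list of values for variables and symbols with three properties. The list agrees with the assignment. The trees, run on it, give $\mathrm{dec}(\mathrm{enc}(v))\ne v$. The tree $Q_v$, run on it, does not exhibit a falsified axiom. This is a $\forall\Sigma^b_1(\alpha)$ sentence.

In $T^1_2(\alpha)$, interpret each symbol by its least witness, or by $*$ if there is none. This is a $P^{NP(\alpha)}$ interpretation satisfying all axioms. The resulting $\mathrm{dec}$ is a $P^{NP(\alpha)}$ function, so $APC_2(\alpha)$ supplies $v$ outside its range. The values read by the relevant trees form the required list. Hence $APC_2(\alpha)\vdash\Phi$.

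Suppose that $T^2_2(\alpha)\vdash\Phi$. Fix all of $\alpha$ except the assignment so that it describes how $G'_N$ is learned from $G_N$. Here $Q_v$ computes $\mathrm{enc}(v)$ and $\mathrm{dec}(\mathrm{enc}(v))$, and then runs the tree for the violated clause. A length $\ell$ polylogarithmic in $N$ suffices.

Any witness for $\Phi$ now exhibits a forbidden pattern of $G'_N$ in the assignment. Proposition 2.4 therefore gives $G'_N$ a realizer of level two and polylogarithmic cost, contrary to Corollary 6.4. ∎

**Remark 6.6.** In particular, $T^2_2(\alpha)$ does not prove the weak pigeonhole principle for $P^{NP(\alpha)}$ functions. Kołodziejczyk and Thapen [2022] proved that the totality of CPLS is provable in $T^2_2(\alpha)$ and not in $APC_2(\alpha)$. Thus the $\forall\Sigma^b_1(\alpha)$ consequences of the two theories are incomparable.

## 7. Related works

*Interactive realizability.* The axioms $(\chi)$ and $(\varphi)$, and the view of values as limits of guesses, come from Berardi and de'Liguoro [2010]. Aschieri [2012] treats Skolem axioms of arbitrary arithmetical complexity, and Berardi and de'Liguoro [2014] study learning over layered knowledge. Those works establish that learning succeeds. Our results bound what realizers can achieve at a given cost.

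*Search problems in bounded arithmetic.* The theories $T^1_2$ and $T^2_2$ were related to PLS and CPLS by Buss and Krajíček [1994] and Krajíček et al. [2007]. Our realizers are a nonuniform form of the Inspector–Adversary games of Thapen [2024], and learnability is close to his counterexample reducibility. We claim no novelty for Section 2. The families in Lemma 2.5 are those of Atserias and Dalmau [2008]. Chains of locally checked reductions, as in Section 3, go back to CPLS and to the game induction principles of Skelley and Thapen [2011].

*Approximate counting.* The theory $APC_2$ is due to Jeřábek [2009], and the study of its search problems to Buss et al. [2014]. The closest earlier result is the opposite non-inclusion of Kołodziejczyk and Thapen [2022]. Their paper and Thapen [2024] pose the separation of $T^2_2(\alpha)$ from higher levels by $\forall\Sigma^b_1(\alpha)$ sentences as an open problem. Since $APC_2(\alpha)\subseteq T^3_2(\alpha)$, Theorem 6.5 implies such a separation, and shows that approximate counting alone already produces it.

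*Restrictions and limits.* Lemma 4.5 is in the spirit of the fixing lemma of Pudlák and Thapen [2019]. Its error is only inverse polynomial, and Lemma 5.5 is what allows us to face exponentially many claims. Replay from short records is modelled on Razborov's [1995] proof of Håstad's switching lemma. Representing a value by its last guess is the idea behind the ODD-MAX-BIT function of Beigel [1994]. The use of sums mentioned in the introduction is the census method of Hemachandra [1989].

## 8. Conclusions

We have characterized when a second level of excluded middle suffices to reason feasibly about objects learned with the first: exactly when the first level suffices for the same reasoning about given objects. For the weak pigeonhole principle this separates approximate counting from $T^2_2$ by a total NP search problem.

All separations here are relative to an oracle, and inversion is proved from level two to level one. It remains to be seen whether it holds from level $k+1$ to level $k$ for every principle, and more generally whether passing to learned data reflects all reductions between search problems.
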